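# A short proof of the O(log² n) replacement bound for online bipartite matching

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bernstein, Holm and Rotenberg proved that the shortest augmenting path protocol makes $O(n\log^2 n)$ replacements when $n$ clients arrive online. We prove this from the definitions in half a page. The proof grows one set of clients and counts its neighbours. It uses no fractional matchings, convex programs or graph decompositions, and it carries over to matroids. In a separate section we show that no deterministic algorithm improves the bound by more than a factor $O((\log\log n)^2)$.

## 1. Introduction

A bipartite graph has a fixed set of *servers*, and $n$ *clients* arrive one at a time, each with all its edges. When a client $c$ arrives, the *shortest augmenting path protocol* (SAP) augments the current matching along a shortest augmenting path starting at $c$. Ties are broken arbitrarily, and if there is no such path SAP does nothing. It is standard that this maintains a maximum matching.

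A *replacement* occurs when an already matched client changes its server. An augmenting path with $2r+1$ edges causes $r$ replacements, and we call $r$ the *cost* of the arrival. An arrival with no augmenting path has cost $0$.

**Theorem 1.** *SAP makes at most $n\log_2 n\,(1+\ln n)$ replacements in total. Hence the total length of its augmenting paths is $O(n\log^2 n)$.*

This is the main theorem of Bernstein, Holm and Rotenberg [3], with an explicit constant. Nothing is assumed about the number of servers or about whether all clients can be matched.

### Previous work

Grove, Kao, Krishnan and Vitter [8] introduced the problem and proved a lower bound of $\Omega(n\log n)$. Chaudhuri, Daskalakis, Kleinberg and Lin [7] proved that SAP achieves $O(n\log n)$ in a random arrival order, and conjectured the same for every order. Bosek, Leniowski, Sankowski and Zych proved the conjecture for forests [5], and obtained $O(n^{3/2})$ for general graphs with a different algorithm [4].

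The $O(n\log^2 n)$ bound of [3] is the best known. Baligács et al. [2] recently showed that it is tight if an adversary may change the matching between arrivals.

I know of two proofs of the bound.

- The original proof [3] assigns loads to servers through a *balanced server flow*. Existence and uniqueness of the loads come from a convex program or a recursive decomposition of the graph.
- The simplest proof so far is due to Buchbinder, Gupta, Hathcock, Karlin and Sarkar [6, §2]. It obtains the same loads as market equilibrium prices, from the optimality conditions of the Eisenberg–Gale convex program.

Having constructed the loads, both proofs establish four facts:

1. Loads never decrease.
2. An arrival does not change loads that are smaller than those of all its neighbours.
3. Loads are at most $1$ once unmatched clients are removed.
4. A server of load $1-\varepsilon$ has an alternating path of length $O(\varepsilon^{-1}\log n)$ to a free server (the Expansion Lemma).

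They then charge path lengths to increases in load.

### What is new

The proof in Section 2 has no loads, so their construction and facts 1 and 2 disappear. In their place is a single set $K$ of clients. This set need not be optimal or canonical in any sense, so we never have to understand how an optimum reacts to an arrival. Fact 3 becomes the observation that $k$ matched clients have at least $k$ neighbours. Fact 4 and the charging become one pigeonhole step and one injection.

Stopping a breadth-first search when it grows slowly is the classical ball-growing technique [1, 9]. The idea that an alternating search cannot grow exponentially for long also underlies the Expansion Lemma of [3]. The new step is to accumulate the balls of different arrivals in one set, measuring the growth of each ball only outside that set.

**Section 2 is the complete proof of Theorem 1.** The later sections are supplements. Section 3 shows that the same argument proves the matroid theorem of [6]. Section 4 gives a lower bound of $\Omega(n(\log n/\log\log n)^2)$ for deterministic algorithms. To my knowledge this bound is new, and it disproves the conjecture of [7].

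## 2. The proof

Write $N(K)$ for the set of servers adjacent to a set $K$ of clients. Later arrivals do not change $N(K)$, and a client that is matched stays matched.

**Lemma 2.** *For every integer $h\ge1$, at most $(n\log_2 n)/h$ arrivals have cost at least $h$.*

*Proof.* Put $\varepsilon=(\log_2 n)/h$. We must bound the number of these arrivals by $\varepsilon n$, so we may assume $\varepsilon\le1$. Then $1+\varepsilon\ge2^{\varepsilon}$, and so $(1+\varepsilon)^h\ge n$.

We maintain a set $K$ of matched clients, initially empty, and track

$$\Phi(K)=(1+\varepsilon)|K|-|N(K)|.$$

Initially $\Phi(K)=0$. Matched clients have distinct partners, so $|N(K)|\ge|K|$, and hence $\Phi(K)\le\varepsilon n$ at all times. It therefore suffices to show that each arrival of cost at least $h$ lets us increase $\Phi(K)$ by at least $1$.

Let $c$ be such an arrival, and consider the matching just before its augmentation. Let $B_i$ be the set of clients reachable from $c$ by an alternating path with at most $2i$ edges, and let $b_i=|B_i\setminus K|$. We have $B_0=\{c\}$ and $c\notin K$, so $b_0=1$. Since $b_h\le n\le(1+\varepsilon)^h$, there is an $i$ with $0\le i<h$ and

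$$b_{i+1}\le(1+\varepsilon)\,b_i. \tag{1}$$

Consider a server $s\in N(B_i)\setminus N(K)$. It is reachable from $c$ by an alternating path with at most $2i+1$ edges. Every augmenting path from $c$ has at least $2h+1$ edges, so $s$ is matched, and its partner lies in $B_{i+1}$. This partner is not in $K$, because $s\notin N(K)$. It is not $c$, because $c$ is unmatched. Distinct servers have distinct partners, so

$$|N(B_i)\setminus N(K)|\le b_{i+1}-1. \tag{2}$$

By (1) and (2),

$$\Phi(K\cup B_i)-\Phi(K)=(1+\varepsilon)\,b_i-|N(B_i)\setminus N(K)|\ge1.$$

After the augmentation every client of $B_i$ is matched, including $c$. So we may replace $K$ by $K\cup B_i$. ∎

*Proof of Theorem 1.* Every cost is less than $n$, so the total cost is

$$\sum_{h=1}^{n}\#\{\text{arrivals of cost at least }h\}\le\sum_{h=1}^{n}\frac{n\log_2 n}{h}\le n\log_2 n\,(1+\ln n).$$

The total length of the augmenting paths is at most twice this, plus $n$. ∎

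## 3. Other consequences of the same argument

**Long paths.** For an integer $L\ge1$, an augmenting path with more than $L$ edges has cost at least $\lceil L/2\rceil$. By Lemma 2, SAP uses at most $2n\log_2 n/L\le 3n\ln n/L$ such paths. This recovers Lemma 6 of [3], which is also used for the running-time bound there.

**Capacities.** The bound does not depend on the number of servers. It therefore holds for servers with capacities, by replacing each server with copies of itself.

**Adversarial matchings.** The proof remains valid if, between arrivals, an adversary replaces the matching by any other matching covering the same clients. In that model Theorem 1 is tight up to a constant factor [2].

**Matroids.** In the setting of [6], each client $c$ brings a set $P_c$ of elements of a matroid, and these sets are disjoint. The algorithm maintains a largest independent set $I$ with at most one element from each $P_c$. As in [6, §3], we discard arrivals that do not increase $|I|$. Thus $I$ has exactly one element from each client that has arrived, and $n$ is its final size.

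Call $x\notin I$ *free* if $I+x$ is independent. For $x\notin I$ and $y\in I$, draw an arc $x\to y$ if $I+x-y$ is independent, and an arc $y\to x$ if $x$ and $y$ belong to the same client. When $c$ arrives, SAP exchanges along a shortest path from $P_c$ to a free element. The cost is the number of elements of $I$ on this path.

The main theorem of [6] bounds the total cost by $O(n\log^2 n)$. In fact Lemma 2, and hence the bound of Theorem 1, holds here unchanged.

*Proof.* Put $N(K)=\bigcup_{u\in K}P_u$ and $\Phi(K)=(1+\varepsilon)|K|-\operatorname{rank}N(K)$. The independent set $I\cap N(K)$ has $|K|$ elements, so $\Phi(K)\le\varepsilon n$.

For an arrival $c$ of cost at least $h$, let $B_i$ consist of $c$ and the clients whose element in $I$ is reachable from $P_c$ by a path containing at most $i$ elements of $I$. Put $b_i=|B_i\setminus K|$ and choose $i<h$ satisfying (1).

Every $x\in N(B_i)\setminus I$ is reachable by a path containing at most $i$ elements of $I$, so it is not free. It has arcs to all other elements of the unique circuit in $I+x$. Hence $I\cap N(B_{i+1})$ spans $N(B_i)$. Exactly $b_{i+1}-1$ elements of $I\cap N(B_{i+1})$ lie outside $N(K)$, so

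$$\operatorname{rank}N(K\cup B_i)-\operatorname{rank}N(K)\le b_{i+1}-1.$$

This replaces (2), and the rest of the proof is the same. ∎

## 4. The bound is nearly optimal

We return to the ordinary matching model, in which only the algorithm changes the matching.

**Theorem 3.** *For every deterministic online algorithm that maintains a maximum matching, and every sufficiently large $n$, there is an instance with $n$ servers and $n$ clients on which the algorithm makes $\Omega\big(n(\log n/\log\log n)^2\big)$ replacements.*

As in the classical $\Omega(n\log n)$ construction [8], we join paths into longer paths. The additional idea is to make the algorithm shift each path many times before it is joined. The instance is built in response to the algorithm's choices, so the proof does not cover randomized algorithms against an oblivious adversary.

### Rods

A *rod of size $\ell$* is a path $s_1c_1s_2\cdots c_{\ell-1}s_\ell$ whose clients $c_i$ have no other neighbours. When these clients are all matched, they leave exactly one server $s_j$ of the rod unused. We call it the *hole*. It is the only server of the rod to which an outside client can be matched.

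Every position of the hole is possible, and it determines the matching on the rod: $c_i$ is matched to $s_i$ for $i<j$ and to $s_{i+1}$ for $i\ge j$. The *far end* of a rod is an end farthest from the hole. If $\ell\ge2$, moving the hole to the far end takes at least $(\ell-1)/2\ge\ell/4$ replacements of the rod's clients.

Two disjoint rods can be *joined* into one by inserting a client adjacent to one end of each.

### The procedure

Fix an integer $b\ge3$. A call $\mathrm{Merge}(U)$ of *depth* $d\ge0$ takes a set $U$ of $b^{d+1}$ disjoint rods of the same size $\ell\ge2$.

If $d=0$, the call joins its $b$ rods into one, using $b-1$ new clients. If $d\ge1$, it does the following.

1. For each rod of $U$, fix its current far end as its *port* for this call.
2. Insert a *pool* of $2b^d$ clients, each adjacent to exactly these ports.
3. Repeat $b-2$ times: select a set $U'$ of $b^d$ rods of $U$, not yet selected by this call, whose ports are currently matched to this pool; then run $\mathrm{Merge}(U')$.
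4. Discard the $2b^d$ rods that were never selected.

Discarded rods stay in the graph but are not used in later calls. A completed call outputs $(b-2)^d$ rods of size $b\ell$, which contain a fraction $(1-2/b)^d$ of the servers of $U$. We check three properties.

**(a) The algorithm matches all clients at all times.** It suffices to exhibit a matching that covers them. At any moment, each call that has a pool has at least $2b^d$ rods it has not selected. These rods have not been passed to a later call or joined to anything, so they are disjoint for different calls. Match each pool to the ports of such rods.

Every other client belongs to exactly one maximal rod among those built so far. Match it within that rod, placing the hole at the port used by a pool client if there is one.

**(b) The selection in step 3 is always possible.** A completed call of depth $d$ inserts $b^{d+1}-(b-2)^d$ clients. This is clear for $d=0$, and follows by induction from

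$$2b^d+(b-2)\big(b^d-(b-2)^{d-1}\big)=b^{d+1}-(b-2)^d.$$

These clients, and the clients of the input rods, have all their neighbours in the input rods. Each of the $b^{d+1}$ input rods has one more server than it has clients. So by (a), once the call is complete, at most $(b-2)^d\le b^d$ other clients can be matched to servers of its input rods.

Now consider step 3 of a call of depth $d$. There are fewer than $b$ completed subcalls, and the input rods of each hold at most $b^{d-1}$ clients of the current pool. Hence at least $b^d$ of the $2b^d$ pool clients are matched to ports of unselected rods. Each rod has only one port, so these rods are distinct.

**(c) A call of depth $d$ forces at least $d/4$ replacements per server in its output.** An input rod that ends up in the output is selected by $d$ nested calls. Between the start of each such call and that selection, the hole of the rod moves to the port. This takes at least $\ell/4$ replacements of the rod's own clients. The $d$ time intervals are disjoint, and different input rods have different clients, so no replacement is counted twice.

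### Proof of Theorem 3

Let $k$ be the largest integer with $(8k^2)^{2k+1}\le n$, and put $b=8k^2$. Then $k=\Theta(\log n/\log\log n)$, and we may assume $k\ge2$.

Start with $n$ servers and pair them into $\lfloor n/2\rfloor$ rods of size $2$. Then perform $k$ rounds. In each round, split the surviving rods into groups of $b^{k+1}$, discard the leftover rods, and run a call of depth $k$ on each group. The outputs are the rods for the next round.

Servers are lost in two ways.

- In one round, the calls discard at most a fraction $1-(1-2/b)^k\le2k/b$ of the servers. Over all rounds this is at most $2k^2n/b=n/4$ servers.
- In one round, there are fewer than $b^{k+1}$ leftover rods, each of size at most $2b^{k-1}$. Over all rounds, counting one possibly unpaired server at the start, this is at most $1+2kb^{2k}\le b^{2k+1}/4\le n/4$ servers.

So the output of every round contains at least $n/2$ servers. By (c), each round forces at least $kn/8$ replacements, for a total of at least $k^2n/8$.

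By (a), at most $n$ clients have arrived, and all are matched. Finally, for each free server add a client adjacent only to that server. This brings the number of clients to exactly $n$. ∎
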